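\documentclass{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Kb}{\overline{\mathcal{K}}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\tfib}{\operatorname{tfib}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Lie}{\operatorname{Lie}}

\begin{document}
\title{Non-trivial cycles of the space of long embeddings of codimension two from hairy graphs of arbitrary loop order}
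\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we study the unknot component of the space of long embeddings $\R^j\to\R^{j+2}$, $j\geq 2$. We show that every top hairy graph homology class of loop order $g\geq 2$ is the leading term of a rational homotopy class of this space. For $j\geq 3$, we show that such leading terms are closed under the Lie bracket of hairy graphs, and we detect iterated brackets by planar graphs. As a corollary, the rational homotopy groups are infinite-dimensional in every degree $i\geq (j-1)^2$. For long $2$-knots in $\R^4$, this is every positive degree.
\end{abstract}

\section*{Introduction}

Let $\K_{n,j}$ be the space of \textit{long embeddings}, that is, smooth embeddings $\R^j\to\R^n$ which agree with the linear inclusion $\iota$ away from a compact set. Let $\Kb_{n,j}$ be the homotopy fiber over $\iota$ of its map to the space of long immersions. Homotopy groups are always based at $\iota$, so they are those of the \textit{unknot component}.

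For $n-j\geq 3$, embedding calculus converges, and Fresse, Turchin and Willwacher \cite{FTW}, after Arone and Turchin \cite{AT}, identified $\pi_*(\Kb_{n,j})\otimes\Q$ with the homology $\HH$ of the \textit{hairy graph complex}. For $n-j=2$, their work still gives a homomorphism
\[
\Theta:\pi_i(\Kb_{j+2,j})\otimes\Q\longrightarrow\widehat{\HH}_i\qquad(i\geq 1)
\]
to the completed homology, but it says nothing about the image. The homology splits into finite-dimensional pieces $\HH(g,s,l)$ according to the loop order $g$, the number $s$ of hairs and the defect $l$. The piece $\HH(g,s,l)$ has \textit{order} $g+s-1$ and degree $(g-1)(j-1)+l$. The part $l=0$, spanned by uni-trivalent graphs, is the \textit{top} homology.

In codimension two, $1$-loop graphs detect ribbon knots \cite{SW}. Budney--Gabai \cite{BG} and Watanabe \cite{Wat} proved that $\pi_{j-1}(\K_{j+2,j})\otimes\Q$ is infinite-dimensional; see also \cite{FM} on the low degrees. Yoshioka \cite{Yos3} constructed cycles for $g=2,3$ and showed, by the configuration space integrals of \cite{Yos2}, that they detect the whole top cohomology in these loop orders. He obtained infinite-dimensionality in degrees $j-1$ and $2(j-1)$, and predicted it in all degrees $(g-1)(j-1)$. The strongest result in this direction known to us is due to Irikura \cite{Iri}. He constructs non-trivial classes from certain uni-trivalent graphs, and deduces infinite-dimensionality in infinitely many degrees when $n=j+2\geq 5$ is odd.

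\medskip
In this paper, we treat all loop orders, all $j\geq2$, and also graphs of positive defect. We say that a class $\alpha\in\HH(g,s,l)$ of positive degree is \textit{realized} if
\[
\Theta(\xi)=\alpha+(\text{terms of higher order})
\]
for some $\xi$. Let $\mathsf L$ be the graph consisting of one edge. Our main result is the following.

\begin{theorem}[Theorems \ref{top}, \ref{closed}, \ref{nonzero}]\label{main}
Let $j\geq 2$ and $n=j+2$.
\begin{itemize}
\item[(1)] For all $g\geq 2$ and $s\geq1$, every class in $\HH(g,s,0)$ is realized.
\item[(2)] If $j\geq 3$, the bracket of two realized classes is realized, and so is the bracket of $\mathsf L$ with a realized class.
\item[(3)] Let $g\geq 2$ and $0\leq l\leq g-1$. Assume $l\neq g-1$ if $g$ is odd, and $l=0$ if $j=2$. Then $\HH(g,s,l)$ contains a non-zero realized class for infinitely many $s$.
\end{itemize}
\end{theorem}

By (1), evaluation on $\Theta$ is a pairing which is non-degenerate with respect to the top cohomology, for every $g\geq 2$. This is the main theorem of \cite{Yos3} without its restriction on $g$, with the Taylor tower in place of the integrals. We do not compare the two kinds of invariants.

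\begin{coro}\label{maincoro}
Let $j\geq2$ and $i=a(j-1)+bj$, where either $a\geq 1$ and $b\geq 0$, or $a=0$ and $b\geq 1$ is odd. Then
\[
\pi_i(\K_{j+2,j})\otimes\Q\qquad\text{and}\qquad \pi_{i-1}\Diff_\partial(S^1\times D^{j+1})\otimes\Q
\]
are infinite-dimensional. In particular, this holds for every $i\geq (j-1)^2$. It holds for every $i\geq1$ if $j=2$, and for every $i\geq 2$ if $j=3$.
\end{coro}

The case $b=0$ is Yoshioka's prediction. The range of defects in (3) is close to the largest possible, since $\HH(g,s,l)=0$ for $l>g$ (Remark \ref{range}). Two things are not proved here. First, we do not show that every class of positive degree is realized. Second, among the positive integers $a(j-1)+bj$ with $a,b\geq0$, the corollary omits $bj$ for even $b\leq j-2$. The natural candidates in these degrees are brackets with $1$-loop classes, and those are represented by non-trivial knots.

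Let us outline the proof. For (1), we move one tube of the unknot along a Samelson product in the complement of some other pieces of the unknot. The resulting family is spherical and Brunnian, so its first non-zero term in the Taylor tower can be computed directly. The pieces are indexed by the planetary systems of \cite{Yos1}. Reading off leading terms from total fibers follows Kosanovi\'c's approach to classical knots \cite{Kos}, and string links made from Samelson products appear in \cite{KKV}. Part (2) follows from smoothing theory and \cite{BW}. For $j=1$, brackets were used to produce non-trivalent classes by Sakai \cite{Sak}, and the operator $[\mathsf L,-]$ is studied in \cite{KWZ}. For (3), we pass from graphs to ribbon graphs as in \cite{Kon} and keep the planar ones. In defect zero this gives a version of the $\mathfrak{gl}_N$ weight system \cite{Bar}, which Dasbach \cite{Das} used for lower bounds. In positive defect we measure how the faces rotate relative to each other.

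\medskip
Section \ref{prelim} collects the results we quote. In Section \ref{construction}, we construct the cycles and prove (1) and (2). In Section \ref{nontriviality}, we prove (3) and Corollary \ref{maincoro}. Throughout, $j\geq2$, $n=j+2$, $\Kb=\Kb_{n,j}$, and homology has rational coefficients.

\section{Preliminaries for construction of cycles}\label{prelim}

\subsection{The hairy graph complex}

\begin{definition}
A \textit{hairy graph} is a finite connected graph with at least one univalent vertex and no bivalent vertex. Loop edges and multiple edges are allowed. Univalent vertices are \textit{ends}, their edges are \textit{hairs}, and the other vertices are \textit{internal}. We write $g$ for the first Betti number, $s$ for the number of ends, $t=g+s-1$ for the order, and $l=\sum_v(\operatorname{val}(v)-3)$, summed over internal vertices, for the defect. The degree is $(g-1)(j-1)+l$.

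An \textit{orientation} is an ordering, up to even permutations, of the edges if $n$ is even, and of the set of all vertices and half-edges if $n$ is odd.
\end{definition}

The complex $HGC$ is spanned by oriented hairy graphs, where reversing the orientation changes the sign. The differential $\delta$ is the sum over all ways to split an internal vertex into two internal vertices joined by an edge. The bracket $[\Gamma_1,\Gamma_2]$ is the signed sum over all ways to identify an end of one graph with an internal vertex of the other. It adds loop orders, adds orders, and has defect $l_1+l_2+1$. Up to a non-zero factor, $[\mathsf L,-]$ is the operator $G$ which attaches a new hair to an internal vertex in all possible ways.

We write $\HH$ for the homology and $\widehat\HH_i$ for the product over all orders of its degree $i$ parts. After completion and a shift of degree by $j$, $HGC$ is the dg Lie algebra of \cite{FTW}. It is dual to the complex used in \cite{Yos3}.

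\subsection{The Taylor tower and its layers}

We replace $\R^j\subset\R^n$ by $D^j\subset D^n$. For an open set $U\subset D^j$ containing $\partial D^j$, let $F(U)$ be the space of embeddings $U\to D^n$ modulo immersions, standard near $\partial D^j$. Thus $F(D^j)\simeq\Kb$. Let $T_kF$ be the Taylor approximation, and let $L_kF$ be the homotopy fiber of $T_kF\to T_{k-1}F$. We write $C_k(M)$ for the ordered configuration space and $\tfib$ for the total homotopy fiber of a cube. We use two facts from \cite{Wei1}.
\begin{itemize}
\item[(W1)] Let $A_1,\dots,A_k$ be disjoint closed sets in the interior of $D^j$, and put $A_R=\bigcup_{a\in R}A_a$. Then the cube $R\mapsto T_{k-1}F(D^j\setminus A_R)$ has contractible total fiber.
\item[(W2)] For $k\geq2$, $L_kF(U)$ is a space of sections over $C_k(U)/\Sigma_k$, standard near the fat diagonal and near $\partial D^j$. The fiber is the total fiber $\B_k$ of the cube of maps forgetting points of $C_k(D^n)$. This description of layers is natural in the functor.
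\end{itemize}
By the Fadell--Neuwirth fibration, $\B_k$ is the total fiber of the cube $R\mapsto\bigvee_{a\in\{2,\dots,k\}\setminus R}S^{n-1}_a$. By the Hilton--Milnor theorem, it is $(k-1)j$-connected, and $\Omega\B_k$ is a retract of $\Omega C_k(D^n)$. Moreover,
\[
\Lie_k:=\pi_{(k-1)j+1}(\B_k)\otimes\Q
\]
is spanned by the iterated Whitehead products in which each sphere $S_a^{n-1}$ occurs exactly once. Truncating $\B_k$ to its lowest homotopy group and applying Poincar\'e duality, we get, for $i=(g-1)(j-1)$,
\begin{equation}\label{lambda}
\lambda:\pi_i(L_kF(D^j))\otimes\Q\longrightarrow\bigl(H_{g(j-1)}(C_k(\R^j))\otimes\Lie_k\otimes\operatorname{sgn}^{\otimes j}\bigr)_{\Sigma_k}.
\end{equation}

Let $E_m$ be the little $m$-disks operad. Let $Y=\Map^h(E_j,E_n^\Q)$ be the derived mapping space to the rationalization of $E_n$, and let $Y_k$ be its analogue for operads truncated at arity $k$.

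\begin{theorem}[\cite{BW, Wei2, FTW, AT}]\label{quoted}
\mbox{}
\begin{itemize}
\item[(i)] There are compatible maps $\Kb\to\Omega^{j+1}Y$ and $T_kF(D^j)\to\Omega^{j+1}Y_k$. The latter are isomorphisms on rational homotopy groups (\cite[Section 1]{BW}, \cite{Wei2}, \cite[Section 10]{FTW}).
\item[(ii)] $Y$ is simply connected and is equivalent to the nerve of the completed hairy graph complex \cite[Theorem 1, Corollary 3]{FTW}. Hence $\pi_{i+j+1}Y\cong\widehat\HH_i$, and Whitehead products correspond to brackets up to sign \cite{Ber}.
\item[(iii)] The completed hairy graph complex is connected, by quasi-isomorphisms preserving $s$ and $t$, to a complex $K=\prod_rK(r)$ whose differential raises $r$ by one. The $(s,t)$-summand of $K(r)$ is
\[
\bigl(H_{(r-s)(j-1)}(C_r(\R^j))\otimes\pi_{tj+1}(\B_r)\otimes\operatorname{sgn}^{\otimes j}\bigr)_{\Sigma_r},
\]
placed in degree $(t-s)(j-1)+t+1-r$. The tower $\pi_{*+j+1}Y_k$ is the homology of the tower of quotients $K_{\leq k}=\prod_{r\leq k}K(r)$, with $K(k)$ corresponding to the $k$-th layer (\cite[Section 10, Corollary 10.13]{FTW}, \cite[Section 5]{AT}).
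\end{itemize}
\end{theorem}

The homomorphism $\Theta$ is defined by (i) and (ii).

\begin{rem}\label{range}
In (iii), the defect is $l=t+1-r$. The summand vanishes unless $s\leq r\leq t+1$, that is, unless $0\leq l\leq g$.
\end{rem}

\begin{lemma}\label{criterion}
Let $g\geq2$, $s\geq1$, $k=g+s$ and $i=(g-1)(j-1)$. Consider the classes $\hat\xi\in\pi_iL_kF(D^j)$ whose image in $\pi_iT_kF(D^j)$ comes from some $\xi\in\pi_i\Kb$. If the elements $\lambda(\hat\xi)$ span the target of \eqref{lambda}, then every class in $\HH(g,s,0)$ is realized.
\end{lemma}

\begin{proof}
Identify $\pi_iL_kF(D^j)\otimes\Q$ with the degree $i$ part of $K(k)$. It is a sum of summands of orders $t\geq k-1$. The summand $P$ of order $k-1$ has $s$ hairs, and has the same dimension as the target of $\lambda$.

In each of the models in (i), the $k$-th layer is a space of lifts against the map from $C_k(\R^n)$ to the homotopy limit of the smaller configuration spaces, or against its rationalization. The fiber of this map is $\B_k$. So $\lambda$ is also defined on the fiber of $Y_k\to Y_{k-1}$, where it is natural under automorphisms of $E_n^\Q$. By formality, multiplying the Poisson bracket by $\mu\in\Q^\times$ gives such an automorphism. It acts by $\mu^t$ on the order $t$ part of $K$ and by $\mu^{k-1}$ on $\Lie_k$. Hence $\lambda$ kills the summands of order greater than $k-1$. Being onto, it is an isomorphism on $P$. Thus the $P$-components of the classes $\hat\xi$ span $P$.

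The order $t$ part of $K$ lies in arities at most $t+1$. So $K\to K_{\leq k}$ is an isomorphism in orders at most $k-1$. Therefore $\Theta(\xi)$ has no component of order less than $k-1$, and its component of order $k-1$ is the homology class of the $P$-component of $\hat\xi$. Finally, $P$ is the whole degree $i$ part of the $(s,k-1)$-summand of $K$, and it consists of cycles. So it maps onto $\HH(g,s,0)$.
\end{proof}

\section{Construction of $g$-loop cycles of $\Kb_{j+2,j}$}\label{construction}

Fix $g\geq2$ and $s\geq1$, and put $k=g+s$ and $i=(g-1)(j-1)$.

\subsection{Planetary systems and boxes}

Following \cite{Yos1}, a \textit{set of planetary systems} is a sequence $S_1,\dots,S_k$ of disjoint subsets of the interior of $D^j$, consisting of $s$ points and $g$ small round $(j-1)$-spheres, each centered at one of the points. The classes $[S_1\times\dots\times S_k]$ represent the products of left-normed brackets, so they span $H_{g(j-1)}(C_k(\R^j))$; see \cite{Sin}. We fix such a sequence. As the target of $\lambda$ consists of $\Sigma_k$-coinvariants, we may assume that $S_1$ is a sphere.

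Write $\R^n=\R\times\R^{n-1}$ and $\R^{n-1}=\R^{j-1}\times\R^2$, and put $p_a=(0,a,0)\in\R^{n-1}$. If $S_a$ is a sphere, let $Q_a\subset\R^{n-1}$ be a round $(j-1)$-sphere of radius $1/100$ centered at $p_a$. If $S_a$ is a point, let $Q_a=\R^{j-1}\times\{(a,0)\}$.

\begin{lemma}
There is an embedding of $\R^n$ in the interior of $D^n$ under which the preimage of $D^j$ is $\bigsqcup_a\R\times Q_a$, and the image of $\R\times Q_a$ is an open tubular neighborhood $N_a$ of $S_a$ in $D^j$.
\end{lemma}

\begin{proof}
If $S_a$ is a point, take a small $n$-ball around it. If $S_a$ is a sphere, take a thin $n$-ball around the upper hemisphere bounded by $S_a$ in $\R^{j+1}$. These balls are disjoint. The interior of the $a$-th ball, with its intersection with $D^j$, is diffeomorphic to $(\R^n,\R\times Q_a)$. All the objects we thickened have codimension at least two, so the complement of $D^j$ and the balls is connected. Join consecutive balls by thin tubes in this complement, and take the interior.
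\end{proof}

From now on we identify $\R^n$ with its image, so that $N_a=\R\times Q_a$.

\subsection{The cycles}

Let $W=[-1,1]^{j-1}\times[0,k+1]\times[-1,1]\subset\R^{n-1}$. Let $A_a\subset N_a$ be the compact set of points at distance at most $1$ from $[0,1]\times W$. For $R\subset\{2,\dots,k\}$, let $Z_R$ be obtained from $W$ by removing the open $1/10$-neighborhoods of those $Q_a$ with $a\geq2$ and $a\notin R$. Its base point is $p_1$, and we put $Z=Z_\emptyset$.

The cube $Z_R$ is equivalent to the cube of wedges $\bigvee_{a\notin R}M_a$ with the collapse maps. Here $M_a$ is the sphere around the removed neighborhood: $M_a\cong S^j$ if $S_a$ is a sphere, and $M_a\cong S^1$ if $S_a$ is a point. We join $M_a$ to $p_1$ through the region where the last coordinate is negative.

Let $\gamma:\R\to Z_R$ be smooth and equal to $p_1$ outside $[0,1]$. Define
\[
f_\gamma(\tau,q)=(\tau,\;q+\gamma(\tau)-p_1)\qquad\text{for }(\tau,q)\in N_1,
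\]
and $f_\gamma=\iota$ elsewhere. This is an immersion of $D^j$. It is an embedding on $D^j\setminus A_R$, and it equals $\iota$ off $A_1$. The linear contraction of $\gamma$ in $W$ gives a path of immersions to $\iota$. We obtain a map of $k$-cubes to $R\mapsto F(D^j\setminus A_R)$, $R\subset\{1,\dots,k\}$, from the cube which is $\Omega Z_R$ for $1\notin R$ and a point for $1\in R$.

\begin{definition}
Let $w$ be an iterated bracket in which each of the letters $2,\dots,k$ occurs once. Evaluating $w$ by Samelson products on the inclusions of the spheres $M_a$ gives an element of $\pi_i(\Omega Z)$, since $g-1$ of these spheres have dimension $j$ and the others are circles. We write $\xi_w\in\pi_i(\Kb)$ for its image under $\gamma\mapsto f_\gamma$.
\end{definition}

The Samelson product vanishes in each $\Omega Z_{\{a\}}$. The cube of wedges has compatible sections, so the product lifts to $\pi_i\tfib(\Omega Z_R)$. By (W1), the cubes obtained from $T_kF$ and $L_kF$ on the sets $D^j\setminus A_R$ have the same total fiber. Hence the image of $\xi_w$ in $T_kF(D^j)$ has a lift $\hat\xi_w\in\pi_iL_kF(D^j)$.

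\subsection{The leading terms of the cycles}

Let $\bar w\in\Lie_k$ be the iterated Whitehead product given by $w$.

\begin{prop}\label{leading}
$\lambda(\hat\xi_w)=\pm[S_1\times\dots\times S_k]\otimes\bar w$.
\end{prop}

\begin{proof}
\textit{Step 1: reduction to an evaluation map.} Put $N=\prod_aN_a$. A configuration of $k$ points which meets every $A_a$ lies in $\prod_aA_a$. So by (W2), the total fiber of the cube $L_kF(D^j\setminus A_R)$ is the space of compactly supported sections over $N$. It maps to $L_kF(D^j)$ by extending sections in the standard way. Contracting each $N_a$ to $(0,p_a)$ contracts $N$ in $C_k(\R^n)$ and trivializes the fibration. Thus $\hat\xi_w$ comes from a class in $\pi_i\Map_c(N,\B_k)$.

Consider the functor $F'(U)=\Map^{\Sigma_k}(C_k(U),C_k(D^n))$. It is polynomial of degree at most $k$, so the evaluation $F\to F'$ factors through $T_kF$. On the fibers of the $k$-th layers it induces the canonical map $\B_k\to C_k(D^n)$. On total fibers it therefore induces
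\[
\Map_c(N,\B_k)\longrightarrow\Map_c(N,C_k(D^n)).
\]
This map is injective on $\pi_i$, because $\Omega\B_k$ is a retract of $\Omega C_k(D^n)$. So it suffices to study the maps
\begin{equation}\label{ev}
(y_1,\dots,y_k)\longmapsto(f_\gamma(y_1),y_2,\dots,y_k),
\end{equation}
where $\gamma\in\Omega Z_R$, $y_a\in N_a$, and $y_a\notin A_a$ for $a\in R$. All deformations below are natural in $R$ and $\gamma$.

\textit{Step 2: shrinking the spheres.} Put $J_a=\R\times\{p_a\}$ if $S_a$ is a sphere, and $J_a=N_a$ if $S_a$ is a point. Shrinking each round sphere $Q_a$ to its center keeps the $k$ points in \eqref{ev} distinct. So our class is pulled back along the proper projection $N\to J=\prod_aJ_a$, whose fiber is $S_1\times\dots\times S_k$. Note that $J$ is a Euclidean space with $i+\dim J=(k-1)j+1$.

For fixed $y_2,\dots,y_k$, the first point now runs along the path $\tau\mapsto(\tau,\gamma(\tau))$ in $\R^n\setminus\{y_2,\dots,y_k\}$, the fiber of $C_k\to C_{k-1}$. Deforming the first coordinate, we replace this path by the loop $\gamma$ in $\{0\}\times Z_R$, inserted in the line $J_1$.

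\textit{Step 3: identifying the fibers.} Write $z=(z',z_n)\in\R^{n-1}\times\R$, separating the last coordinate. On the tube
\[
\{z\mid z_n>0,\ |z'-y_a'|<\min(z_n,1/20)\}
\]
above $y_a$, send $z$ to $(z'-y'_a)/\min(z_n,1/20)\in D^{n-1}/\partial D^{n-1}=S_a^{n-1}$. Send the complement of these disjoint tubes to the base point. This is a homotopy equivalence from $\R^n\setminus\{y_2,\dots,y_k\}$ to $X=\bigvee_{a\geq2}S_a^{n-1}$, depending continuously on the $y_a$.

The line $J_1$ misses all the tubes. If $y_a\notin A_a$, the $a$-th tube misses $\{0\}\times W$. Writing $J_a^+$ for the one-point compactification, we thus get a map of cubes
\[
\phi:Z_R\longrightarrow\Map\Bigl(\prod_{a\geq2,\ a\notin R}J_a^+,\;X\Bigr),
\]
and our class is the image of the Samelson product under $\Omega\phi$. The restriction of $\phi$ to $M_a$ depends only on $y_a$. It is a map $M_a\wedge J_a^+\to S_a^{n-1}$ of degree $\pm1$, since there is exactly one pair $(z,y_a)$ with $z\in M_a$ directly above $y_a$, and it is transverse.

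\textit{Step 4: the Samelson product.} The loop map $\Omega\phi$ preserves Samelson products, and commutators in $\Map(\prod J_a^+,\Omega X)$ are computed pointwise. So, at the initial vertex of the cube, our class is the pullback along $\prod_{a\geq2} J_a^+\to\bigwedge_{a\geq2} J_a^+$ of $\pm w$ evaluated on the generators of $\pi_{n-2}\Omega X$. The total fiber of the looped cube is $\Map_*(\bigwedge_{a\geq2} J_a^+,\Omega X)$. Its homotopy groups inject into those of the initial vertex, because the cube is split. Hence the class in $\pi_i\Map_c(J,X)=\pi_{(k-1)j+1}X$ is $\pm\bar w$.

The pullback of the generator of $H_c^{\dim J}(J)$ to $N$ is Poincar\'e dual to $S_1\times\dots\times S_k$. This proves the formula.
\end{proof}

\begin{theorem}\label{top}
For $g\geq2$ and $s\geq1$, every class in $\HH(g,s,0)$ is realized.
\end{theorem}

\begin{proof}
As the planetary systems and $w$ vary, the elements in Proposition \ref{leading} span the target of $\lambda$. Apply Lemma \ref{criterion}.
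\end{proof}

\subsection{Cycles of positive defect}

\begin{theorem}\label{closed}
Let $j\geq3$. If $\alpha$ and $\beta$ are realized, so are $[\alpha,\beta]$ and $G\alpha$.
\end{theorem}

\begin{proof}
Let $V=\mathrm{TOP}(n)/\mathrm{TOP}(n,j)$ be the topological Stiefel manifold. Boavida de Brito and Weiss \cite[Section 1]{BW} give a commutative diagram
\[
\begin{array}{ccccc}
\Emb_\partial(D^j,D^n)&\longrightarrow&\Emb^{\mathrm{TOP}}_\partial(D^j,D^n)&\longrightarrow&\mathcal C\\
\downarrow&&\downarrow&&\downarrow\\
\operatorname{Imm}_\partial(D^j,D^n)&\longrightarrow&\Omega^jV&\longrightarrow&\Omega^j\Map^h(E_j,E_n).
\end{array}
\]
Here $\mathcal C$ is a contractible space of maps between configuration categories, and the last horizontal arrow is induced by a based map $V\to\Map^h(E_j,E_n)$. The diagram exists in every codimension, as it only uses that topological embeddings induce maps of configuration categories. Its outer rectangle defines $\Kb\to\Omega^{j+1}Y$.

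Since $n\geq5$, smoothing theory shows that the left square is homotopy cartesian over the component of the trivial knot, and this component of $\Emb_\partial^{\mathrm{TOP}}$ is contractible. See \cite{Las}, and \cite{ST} for the statement in codimension two. Hence $\pi_i\Kb\cong\pi_{i+j+1}V$ for $i\geq1$, and $\Theta$ is induced by $V\to Y$. By Theorem \ref{quoted}(ii), the image of $\Theta$ is closed under brackets, and under brackets with the image of $\pi_2V$.

We have $\pi_2Y=\Q\mathsf L$ by \cite[Introduction]{FTW}. The generator of $\pi_2(O(n)/O(2))$ moves the last vector of a $j$-frame over $S^2$. In arity two it gives the map
\[
S^2\times S^{j-1}\to S^{j+1},\qquad(v,z)\mapsto(z_1,\dots,z_{j-1},z_jv).
\]
This map is generically two-to-one, and its deck transformation $(v,z_j)\mapsto(-v,-z_j)$ preserves orientation. So it has degree $\pm2$, and a non-zero multiple of $\mathsf L$ comes from $\pi_2V$.

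The bracket adds orders. So the bracket of $\alpha+(\text{higher order})$ and $\beta+(\text{higher order})$ is $[\alpha,\beta]+(\text{higher order})$, and likewise for $\mathsf L$.
\end{proof}

\section{Non-triviality of $g$-loop cycles of $\Kb_{j+2,j}$}\label{nontriviality}

It remains to find non-zero homology classes among those given by Theorems \ref{top} and \ref{closed}. All graphs in this section have $g\geq2$.

\subsection{The planar graph complex}

A \textit{planar structure} on a hairy graph consists of cyclic orders at the vertices for which the thickened surface has genus zero, and a numbering $0,\dots,g$ of its boundary circles $\partial_0,\dots,\partial_g$. We also call these circles \textit{faces}, and we orient them as the boundary. Each hair marks a point on one face. A \textit{corner} is an angle between consecutive half-edges at an internal vertex. A graph with a planar structure has no non-trivial automorphism, since it has at least three numbered faces.

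For $m=(m_0,\dots,m_g)$, let $C(m)$ be spanned by planar graphs with $m_q$ hairs on face $q$, graded by defect. For both parities of $n$, we orient these graphs as for odd $n$: an orientation is a product of anticommuting symbols, one for each vertex and half-edge. The differential is the sum of the splittings compatible with the cyclic orders. A splitting multiplies the orientation on the left by $e\,e'\,v'$, where $v'$ is the new vertex, and $e,e'$ are the halves of the new edge at the old and the new vertex.

A uni-trivalent planar graph has a canonical orientation. It is the product of the even monomials $v\,a\,b\,c$, for each internal vertex $v$ with half-edges $a,b,c$ in cyclic order, and $u\,a$, for each end $u$ with half-edge $a$. Let $\epsilon:C(m)_0\to\Q$ take the value $1$ on canonically oriented graphs. The two splittings of a $4$-valent vertex differ by a cyclic permutation of four half-edges, which is odd. Hence $\epsilon\delta=0$.

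Define $\rho_m:HGC\to C(m)$ by summing over all planar structures with the hair numbers $m$. For even $n$ we must convert orientations. The cellular chain complex of a graph identifies an odd orientation with an ordering of the edges together with an orientation of $H_1$ \cite{CV}, and we orient $H_1$ by the basis $\partial_1,\dots,\partial_g$.

A planar structure on a splitting of $\Gamma$ is the same as a planar structure on $\Gamma$ with a compatible splitting. So $\rho_m$ commutes with $\delta$, up to a sign depending only on the gradings. Let $1_q$ be the $q$-th unit vector. Let $G_q:C(m)\to C(m+1_q)$ attach a hair at the corners of face $q$ in all possible ways, multiplying the orientation on the left by the three new symbols. Then, in the same way,
\begin{equation}\label{rhoG}
\rho_mG=\pm\sum_qG_q\,\rho_{m-1_q}.
\end{equation}

\subsection{Non-triviality of top classes}

For a class $\alpha$ of defect zero, put
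\[
\mathcal W(\alpha)=\sum_m\epsilon(\rho_m\alpha)\,x_0^{m_0}\cdots x_g^{m_g}.
\]
Let $\chi$ be the trivial character of $\Sigma_{g+1}$ for odd $n$, and the sign character for even $n$. Renumbering the faces by $\sigma$ multiplies $\epsilon$ by $\chi(\sigma)$, so $\mathcal W(\alpha)$ is $\chi$-symmetric. Write $\operatorname{Sym}_\chi f=\sum_\sigma\chi(\sigma)\,\sigma f$.

\begin{prop}\label{weight}
If $s\geq1$ and $s\equiv g(n+1)\pmod 2$, then $\mathcal W(\HH(g,s,0))$ contains every $\chi$-symmetric homogeneous polynomial of degree $s$ which is invariant under $x_q\mapsto x_q+c$ (all $q$).
\end{prop}

\begin{proof}
Let $\Gamma_0$ be the theta graph if $g=2$, and a $3$-connected planar trivalent graph with $g$ loops if $g\geq3$. By Whitney's theorem, it has exactly two systems of cyclic orders of genus zero, and they are mirror images. Fix one, and let $p(e),q(e)$ be the faces on the two sides of the edge $e$. Let $\Gamma$ be obtained by putting $s_e$ hairs on each edge $e$, where $\sum s_e=s$.

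Each hair may lie on either side of its edge, and changing the side changes the sign of $\epsilon$. Taking the mirror image reverses $2g-2+s$ cyclic orders and $g$ basis vectors of $H_1$. So it multiplies $\epsilon$ by $(-1)^{s+g(n+1)}=1$. Therefore
\begin{equation}\label{formula}
\mathcal W(\Gamma)=\pm2\operatorname{Sym}_\chi\prod_e(x_{p(e)}-x_{q(e)})^{s_e}.
\end{equation}
The dual graph is connected, so these differences generate the translation-invariant polynomials.
\end{proof}

The translation-invariant symmetric polynomials form a polynomial ring on generators of degrees $2,\dots,g+1$. The antisymmetric ones are their multiples by the Vandermonde determinant. So $\dim\HH(g,s,0)$ grows at least like a positive multiple of $s^{g-1}$, for $s$ of the stated parity.

\subsection{Angle invariants}

We use the following construction. Let $\Lambda$ be an abelian group. Let $\tilde C$ be a non-negatively graded complex of free $\Q[\Lambda]$-modules with a $\Lambda$-invariant augmentation $\tilde C\to\Q$. The augmentation lifts, uniquely up to homotopy, to a chain map into a free resolution of $\Q$. This gives
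\[
\Phi:H_*(\tilde C_\Lambda)\longrightarrow H_*(\Lambda;\Q).
\]
By uniqueness, $\Phi$ is natural for augmentation-preserving chain maps which are equivariant along a homomorphism of groups. It also takes tensor products to cross products.

\begin{definition}
Assume that all $m_q\geq1$. For $1\leq p\leq g$, cap off all faces except $\partial_0$ and $\partial_p$ to get an annulus. An \textit{angle structure} on a graph in $C(m)$ consists of $\Q$-valued functions $\theta_1,\dots,\theta_g$. The function $\theta_p$ is defined on the homotopy classes of paths in the $p$-th annulus from a marked point of $\partial_0$ to a marked point of $\partial_p$. We require that sliding the endpoint on $\partial_q$ ($q=0,p$) forward to the next marked point increases $\theta_p$ by $1/m_q$.
\end{definition}

A full forward turn of either endpoint changes a path by the same generator of the fundamental group of the annulus. So angle structures exist and form a torsor under $\Q^g$. Splitting a vertex does not change the marked surface. Hence graphs with angle structures span a complex $\tilde C(m)$ of free $\Q[\Q^g]$-modules, augmented by $\epsilon$, with coinvariants $C(m)$. We obtain
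\[
\Phi:H_l(C(m))\longrightarrow H_l(\Q^g;\Q)=\textstyle\bigwedge^l\Q^g,
\]
which equals $\epsilon$ for $l=0$. Let $e_1,\dots,e_g$ be the basis of $\Q^g$, and put $e_0=e_1+\dots+e_g$.

\begin{lemma}\label{rotate}
For a cycle $z\in C(m)$ and $0\leq q\leq g$, we have
\[
\Phi(G_qz)=\pm\frac1{m_q+1}\,e_q\wedge\Phi(z),
\]
with a sign independent of $q$, $m$ and $z$.
\end{lemma}

\begin{proof}
Let $\hat C$ be the variant of $C(m)$ in which one hair $h_0$ on face $q$ is distinguished. Let $\hat z$ be the average of $z$ over the choices of $h_0$. Then $\Phi(\hat z)=\Phi(z)$ by naturality. Let $h_r$ ($r\in\Z$) be the $r$-th hair after $h_0$ along $\partial_q$. Let $S$ be the cellular chain complex of $\R$ with vertex set $\Z$. Define $\psi:S\otimes\hat C\to C(m+1_q)$ as follows.
\begin{itemize}
\item $\psi(r\otimes\Gamma)$ is $\Gamma$ with $h_r$ replaced by a \textit{fork}, that is, by an edge ending in a trivalent vertex with two hairs. Its orientation is that of $\Gamma$ times the canonical monomials of one new trivalent vertex and one new end.
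\item $\psi([r,r+1]\otimes\Gamma)$ is the sum of those terms of $G_q\Gamma$ in which the new hair lies between $h_r$ and $h_{r+1}$.
\end{itemize}
A splitting of a term of $\psi([r,r+1]\otimes\Gamma)$ either comes from a splitting of $\Gamma$, or moves the new hair onto one of the two edges next to its corner. The last two terms have opposite signs, by the same local computation as for $\epsilon\delta=0$. These signs depend only on whether the hair moves forward or backward along the face. So these terms telescope, leaving the forks at $h_r$ and $h_{r+1}$. Thus, after one universal choice of sign for the edges of $S$, $\psi$ is a chain map preserving augmentations.

We lift $\psi$ to angle structures. If $q\notin\{0,p\}$, we keep $\theta_p$. Otherwise, take a path $c$ with an endpoint at $h_0$, and slide this endpoint along $\partial_q$ as prescribed by the cell of $S$.
\begin{itemize}
\item For the cell $r$, the path to the first hair of the fork is given the value $\theta_p(c)+r/(m_q+1)$.
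\item For the cell $[r,r+1]$, the path to the new hair is given the value $\theta_p(c)+(r+1)/(m_q+1)$.
\end{itemize}
These rules agree under the differential, because the new hair becomes the second hair of the fork at $r$ and the first hair of the fork at $r+1$.

Replacing $r$ by $r+m_q$ gives the same graph. It adds a full turn to the path, but adds only $m_q/(m_q+1)$ to its value. So it changes the angle structure by $-e_q/(m_q+1)$. Let the generator of $\Z$ act on $S$ by this translation by $m_q$. The lift is then equivariant along
\[
\Z\times\Q^g\to\Q^g,\qquad(d,v)\mapsto v-d\,e_q/(m_q+1).
\]
On coinvariants, it sends the product of the fundamental class of the circle with $\hat z$ to $\pm G_qz$. The formula follows from the naturality and multiplicativity of $\Phi$.
\end{proof}

For $z'\in C(m')$ and $z''\in C(m'')$, let $\langle z',z''\rangle$ be the sum over all ways to join a hair on face $0$ of $z'$ and a hair on face $0$ of $z''$ into one edge. The two faces numbered $0$ merge into the new face $0$. The other faces are numbered consecutively, those of $z'$ first. The orientation is the product of the two orientations, with the monomials $u\,a$ of the two ends deleted. We identify $\Q^{g'+g''}$ with $\Q^{g'}\oplus\Q^{g''}$, so that $e_0=e_0'+e_0''$.

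\begin{lemma}\label{glue}
If $z',z''$ are cycles and $m_0',m_0''\geq2$, then $\Phi\langle z',z''\rangle=m_0'm_0''\,\Phi(z')\wedge\Phi(z'')$.
\end{lemma}

\begin{proof}
Distinguish a hair on face $0$ in each factor. Joining the distinguished hairs is a chain map preserving $\epsilon$. In each factor, the hair following the distinguished one survives. Keeping the values of the $\theta_p$ on the paths which start at this hair, we get an equivariant lift to angle structures. Summing over the distinguished hairs gives the factor $m_0'm_0''$.
\end{proof}

Let $\{z',z''\}$ be the sum over all ways to attach a hair on face $0$ of one factor to a corner on face $0$ of the other. Its orientation is obtained by moving the attached end to the left of the product and deleting it. If $z'$ has defect $l'$, then
\begin{equation}\label{BV}
\{z',z''\}=\langle G_0z',z''\rangle+(-1)^{l'}\langle z',G_0z''\rangle-G_0\langle z',z''\rangle.
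\end{equation}
Indeed, in the first two terms on the right, joining the new hair gives the left side, and joining two old hairs gives $G_0\langle z',z''\rangle$. For cycles with $m_0',m_0''\geq 2$, Lemmas \ref{rotate} and \ref{glue} now give
\begin{equation}\label{bracketformula}
\Phi\{z',z''\}=(c'e_0'+c''e_0'')\wedge\Phi(z')\wedge\Phi(z''),\qquad
c'=\pm m_0''\pm\frac{m_0'm_0''}{m_0'+m_0''-1},
\end{equation}
for some $c''\in\Q$. Since $m_0''\geq2$, we have $c'\neq0$ whatever the signs are.

\subsection{Non-triviality of iterated brackets}

\begin{definition}
A class $\beta\in\HH(g,s,l)$ is \textit{visible} if $\Phi(\rho_m\beta)\neq0$ for some $m$ with $m_0\geq3$ and $m_1,\dots,m_g\geq1$. In particular, a visible class is non-zero.
\end{definition}

\begin{lemma}\label{start}
For each $g\geq2$ and infinitely many $s$, there is $\alpha\in\HH(g,s,0)$ such that both $\alpha$ and $G\alpha$ are visible.
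\end{lemma}

\begin{proof}
For $u\in\Q^{g+1}$ with $\sum u_q=0$, the coefficient of $x^m$ in $\operatorname{Sym}_\chi(u\cdot x)^{|m|}$ is a multinomial coefficient times $a_m(u)=\operatorname{Sym}_\chi u^m$. The powers of such linear forms span the translation-invariant polynomials. There is a non-zero $\chi$-symmetric translation-invariant polynomial whose degree has the parity in Proposition \ref{weight}: take $1$ or the Vandermonde determinant, multiplied by the cubic generator if necessary. So some $a_m$, with $|m|$ of this parity, is non-zero on the hyperplane $\sum u_q=0$. The same holds for
\[
a_{m+(2d,\dots,2d)}=(u_0\cdots u_g)^{2d}a_m\qquad(d\geq2).
\]
By Proposition \ref{weight}, for infinitely many $s$ there is thus an $\alpha$ for which $\mathcal W(\alpha)=\sum\varphi_mx^m$ has a coefficient $\varphi_{m^*}\neq0$ with all $m_q^*\geq4$. Such an $\alpha$ is visible.

Put $m=m^*+1_0$ and $b_q=\varphi_{m-1_q}/m_q$. By \eqref{rhoG} and Lemma \ref{rotate},
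\begin{equation}\label{Galpha}
\Phi(\rho_mG\alpha)=\pm\sum_{q=0}^gb_qe_q=\pm\sum_{p=1}^g(b_0+b_p)e_p.
\end{equation}
Since $b_0\neq0$, two of the numbers $b_0,b_1,b_2$ have non-zero sum. Renumbering the faces permutes the $b_q$ up to a common sign, so we may assume $b_0+b_1\neq0$. Hence $G\alpha$ is visible.
\end{proof}

\begin{prop}\label{step}
If $\beta$ is visible, there is a $2$-loop top class $\alpha$ such that $[G\alpha,\beta]$ is visible.
\end{prop}

\begin{proof}
Let $\beta$ have $s$ hairs, and let $m''$ show that it is visible. Choose $m_1,m_2>s$ such that $d=m_1+m_2-1\equiv n+1\pmod2$. Choose $M_1,M_2>d$ such that $M=M_1+M_2\equiv d\pmod2$. Let $\alpha$ be the theta graph with $M_1$, $M_2$ and $d$ hairs on its three edges.

Every face of a planar structure on $\alpha$ has at most $M$ hairs, and only the face bounded by the first two edges can have $M$. By \eqref{formula}, the coefficient of $x_0^M$ in $\mathcal W(\alpha)$ is $\pm4(x_1-x_2)^d$.

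Put $m'=(M,m_1,m_2)$ and $z'=\rho_{m'}G\alpha$. In formula \eqref{Galpha} for $m'$, the binomial theorem gives
\[
b_1=-b_2=\pm\frac{4\,d!}{m_1!\,m_2!}.
\]
Therefore
\begin{equation}\label{key}
e_0'\wedge\Phi(z')=\pm(b_2-b_1)\,e_1\wedge e_2\neq0.
\end{equation}

Put $z''=\rho_{m''}\beta$ and $m=(M+m_0''-1,\,m_1,\,m_2,\,m_1'',m_2'',\dots)$. A planar structure on a term of $[G\alpha,\beta]$ comes from planar structures on a term of $G\alpha$ and a term of $\beta$, by attaching a hair of one at a corner of the other. One face of each is merged, and all other faces keep their hairs. Suppose the resulting hair numbers are $m$.
\begin{itemize}
\item Face $0$ has at least $M+2$ hairs. This is more than any face of $G\alpha$ or of $\beta$ has. So face $0$ is the merged face.
\item Faces $1$ and $2$ have more than $s$ hairs. So they are the two remaining faces of $G\alpha$, and all later faces come from $\beta$.
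\end{itemize}
It follows that $\rho_m[G\alpha,\beta]=\pm\{z',z''\}$. The two halves of the bracket have the same relative sign on both sides. Indeed, on each side this sign is the one which cancels the terms of $\delta$ in which a trivalent vertex joins the two graphs and a hair.

Now apply \eqref{bracketformula}. The part of $\Phi\{z',z''\}$ of degree two in $e_1,e_2$ is $c'e_0'\wedge\Phi(z')\wedge\Phi(z'')$. It is non-zero by \eqref{key}, since $\Phi(z'')\neq0$ involves only the other variables.
\end{proof}

\begin{theorem}\label{nonzero}
Under the assumptions of Theorem \ref{main}(3), $\HH(g,s,l)$ contains a non-zero realized class for infinitely many $s$.
\end{theorem}

\begin{proof}
Put $r=\lfloor l/2\rfloor$. The assumptions give $g-2r\geq2$. Take a top class $\alpha$ of loop order $g-2r$ as in Lemma \ref{start}, with arbitrarily many hairs. Start from $\alpha$ if $l$ is even, and from $G\alpha$ if $l$ is odd. Apply Proposition \ref{step} $r$ times. Each application adds $2$ to the loop order and $2$ to the defect, and increases the number of hairs. The result is a visible class of loop order $g$ and defect $l$. It is realized by Theorem \ref{top} and, if $l>0$, by Theorem \ref{closed}.
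\end{proof}

\begin{proof}[Proof of Corollary \ref{maincoro}]
If $j=2$, we may assume $b=0$. Apply Theorem \ref{nonzero} with $g=a+b+1$ and $l=b$; the degree is then $i$. Elements whose non-zero leading terms have distinct orders are linearly independent. So $\pi_i(\Kb)\otimes\Q$ is infinite-dimensional. The space of long immersions is $\Omega^j(O(n)/O(2))$, which has finitely generated homotopy groups. Hence $\pi_i(\K_{j+2,j})\otimes\Q$ is infinite-dimensional too.

The space $\Omega^jSO(2)$ of normal framings is contractible. So isotopy extension gives a fiber sequence
\[
\Diff_\partial(S^1\times D^{j+1})\longrightarrow\Diff_\partial(D^n)\longrightarrow\K_{j+2,j}.
\]
The first map is onto on homotopy groups, since diffeomorphisms of $D^n$ can be shrunk into a small disk in $S^1\times D^{j+1}$. Thus $\pi_i(\K_{j+2,j})$ injects into the abelian group $\pi_{i-1}\Diff_\partial(S^1\times D^{j+1})$.

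Finally, every integer at least $(j-1)(j-2)$ is a non-negative integral combination of $j-1$ and $j$. So every $i\geq(j-1)^2$ has the required form with $a\geq1$. For $j=3$, the degrees $2$ and $3$ are given by $(a,b)=(1,0)$ and $(0,1)$.
\end{proof}

\end{document}
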